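\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mass}{\operatorname{mass}}

\title{Hubs in Cycles of Linked Sets: a $k^{5+o(1)}$ Bound for Directed Cycle Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed, Robertson, Seymour and Thomas [Combinatorica 1996] showed that a digraph without $k$ disjoint directed cycles can be made acyclic by deleting at most $f(k)$ vertices, for some function $f$. Hatzel, Kreutzer, Milani and Muzi [FOCS 2024] bounded $f$ by a power tower, and Campos, Ibiapina, Lopes, Nogueira and Sau [arXiv 2026] recently bounded it by a polynomial of degree $20\,031\,569$. We prove that $f(k)\le k^5\cdot 2^{O(\sqrt{\log k})}$. This also improves the $O(k^6)$ bound known when every vertex may be used by two cycles.

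Our proof does not construct a cylindrical grid. It uses a random walk to find a cyclic sequence of highly linked clusters. It then shows that any six consecutive acyclic clusters either give $k$ disjoint cycles at once or contain a \emph{hub}, in which one path can change between any two of many tracks without touching the others.
\end{abstract}

\section{Introduction}

By a classical theorem of Erd\H{o}s and P\'osa \cite{EP}, an undirected graph without $k$ disjoint cycles has a set of $O(k\log k)$ vertices meeting all its cycles, and this order of growth is best possible. Younger \cite{You} conjectured in 1973 that directed cycles satisfy such a duality with some function $f(k)$. Replacing edges by pairs of opposite arcs would create cycles of length two, so the undirected lower bound does not transfer verbatim, but $f(k)=\Omega(k\log k)$ was observed by Alon (see \cite{RRST}).

Reed, Robertson, Seymour and Thomas \cite{RRST} confirmed the conjecture with a non-elementary function. Hatzel, Kreutzer, Milani and Muzi \cite{HKMM1} reduced it to a power tower of height~8 and asked whether a polynomial suffices. Campos, Ibiapina, Lopes, Nogueira and Sau \cite{CILNS} recently gave a positive answer. From a polynomial version of the Directed Grid Theorem they derive $f(k)=O(k^{20\,031\,569})$, without trying to optimise the degree.

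Small exponents were known for relaxations and special cases. Masa\v{r}\'ik, Muzi, Pilipczuk, Rz\k{a}\.zewski and Sorge \cite{MMPRS} obtained $O(k^6)$ if every vertex may lie on two of the cycles, and $O(k^4)$ if it may lie on four. Galby, Sharma and van der Steenhoven \cite{GSS} obtained $O(k^4)$ for arc-disjoint cycles in Eulerian digraphs.

We prove the following bound for vertex-disjoint cycles in arbitrary digraphs.

\begin{theorem}\label{thm:main}
There is a constant $c$ such that, for every $k\ge 2$, every digraph contains $k$ pairwise vertex-disjoint cycles or has a feedback vertex set of size at most $k^5\cdot 2^{c\sqrt{\log k}}$.
\end{theorem}

We do not reach the lower bound $\Omega(k\log k)$. Section~\ref{sec:conclusion} accounts for the remaining gap.

The proof uses no result of \cite{HKMM1} or \cite{CILNS}, but it builds on several earlier ideas. Our central object is a relaxation of the cycles of well-linked sets of \cite{HKMM1,HKMM2}, which descend from the path-of-sets systems of Chekuri and Chuzhoy \cite{CC}. The cut-matching game was used to obtain Eulerian subgraphs of low congestion by Chekuri, Ene and Pilipczuk \cite{CEP}. The distinction between sparse and dense intersection graphs appears in \cite{RW,MMPRS}. Chuzhoy and Tan \cite{CT} chain well-linked clusters by an argument on chains and antichains, as we do. Our hubs come from a directed, time-respecting form of the alternative between many leaves and a long bare path of Leaf and Seymour \cite{LS}. Closing cycles along a monotone subsequence goes back to \cite{RRST}. Further sources are named where they are used.

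Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} outlines the proof. In Section~\ref{sec:strands} we obtain a family of paths with many intersections. We turn it into a path of sets in Section~\ref{sec:path}, and close this into a cycle in Section~\ref{sec:closing}. In Section~\ref{sec:hubs} we construct the hubs and prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Digraphs.}
All digraphs are finite, paths and cycles are directed, and \emph{disjoint} means vertex-disjoint. We write $\nu(D)$ for the maximum number of disjoint cycles in $D$ and $\tau(D)$ for the minimum size of a feedback vertex set. Subdividing arcs does not change $\nu$. Every acyclic digraph is equipped with a topological order $\prec$, to which the words \emph{earlier} and \emph{later} refer. Logarithms are to base~2.

\paragraph{Linkages.}
An $A$-$B$-\emph{linkage} is a set of disjoint paths from $A$ to $B$, and its \emph{order} is the number of paths. By Menger's Theorem, the largest order equals the smallest size of a set meeting all $A$-$B$-paths. A set $Y$ is \emph{well-linked} if, for all $A,B\subseteq Y$ of equal size, there is an $A$-$B$-linkage of order $|A|$.

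For an integer $\alpha\ge1$, we say that $Z$ is \emph{$\alpha$-linked} to $Z'$ in $S$ if, for all $A\subseteq Z$ and $B\subseteq Z'$, the digraph $S$ contains an $A$-$B$-linkage of order at least $\min(|A|,|B|)/\alpha$. Equivalently, $S-X$ contains an $A$-$B$-path whenever $|A|,|B|>\alpha|X|$. In particular, every vertex of $Z$ reaches every vertex of $Z'$.

\begin{definition}
A \emph{cycle of $\alpha$-linked sets} of width $w$ and length $M$ consists of disjoint vertex sets $Z_0,\dots,Z_M$ of size $w$ and subgraphs $S_0,\dots,S_M$, called \emph{clusters}, with the following properties. Indices are taken modulo $M+1$.
\begin{enumerate}[label=(C\arabic*)]
\item $Z_{i-1}$ is $\alpha$-linked to $Z_i$ in $S_i$. The vertices of $Z_{i-1}$ are sources of $S_i$, and those of $Z_i$ are sinks.
\item The vertices of $Z_i$ lie only in $S_i$ and $S_{i+1}$, and no vertex outside $\bigcup_i Z_i$ lies in two clusters.
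\item $S_1,\dots,S_M$ are acyclic.
\end{enumerate}
\end{definition}

\begin{observation}\label{obs:compose}
For $1\le j\le M$, the set $Z_i$ is $2\alpha$-linked to $Z_{i+j}$ in $S_{i+1}\cup\dots\cup S_{i+j}$.
\end{observation}
\begin{proof}
Let $|A|,|B|>2\alpha|X|$. If $A$ reaches more than $\alpha|X|$ vertices of $Z_t$ avoiding $X$, then it reaches all but at most $\alpha|X|$ vertices of $Z_{t+1}$, and hence more than $\alpha|X|$ of them. So it eventually reaches $B$.
\end{proof}

\paragraph{Results from the literature.}
Apart from textbook facts, we need three theorems.

\begin{theorem}[Erd\H{o}s and Szekeres \cite{ES}]\label{thm:es}
Every sequence of more than $(t-1)^2$ distinct numbers has a monotone subsequence of length $t$.
\end{theorem}

\begin{theorem}[Khandekar, Rao and Vazirani \cite{KRV}]\label{thm:krv}
Let $Y$ be a set of even size $n$. Suppose that every partition of $Y$ into two halves is assigned a perfect matching between these halves. Then there are $r=O(\log^2n)$ such partitions whose matchings form a multigraph in which every $S\subseteq Y$ with $|S|\le n/2$ is left by at least $|S|/2$ edges.
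\end{theorem}

The third is the confluent flow theorem, which we state with unit demands and with all arcs reversed.

\begin{theorem}[Chen, Kleinberg, Lov\'asz, Rajaraman, Sundaram and Vetta \cite{CKL}]\label{thm:confluent}
Let $A$ be a set of sources of a digraph, and let $B$ be a set of vertices. Suppose that some flow from $A$ delivers one unit to every vertex of $B$, with at most $c$ units passing through any vertex, ends included. Then there are disjoint out-arborescences rooted in $A$ which cover $B$ and each contain at most $c(1+\ln|A|)$ vertices of $B$.
\end{theorem}

\section{Proof overview}\label{sec:overview}

In this outline we ignore factors of the form $2^{O(\sqrt{\log n})}$. By induction, we may assume that $D$ has a minimum feedback vertex set $T$ and a well-linked set of comparable size $n$. From these we obtain about $n$ closed walks of low congestion, each meeting $T$ only a few times. If there are no $k$ disjoint cycles, an average walk meets about $n/k$ others. The pieces of these walks in the acyclic digraph $D-T$ are our \emph{strands}.

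Next we show that strands of average degree $Mw$ yield $M$ consecutive linked clusters of width $w$. We run a random walk that occasionally switches between strands. At a time scale where its entropy grows slowly, typical pieces of the walk can be grouped into \emph{boxes}, inside which most entries are robustly connected to most exits. Counting paths shows that many boxes can be linked in series.

To close this sequence, we use that the strands are joined by paths which meet $T$ only a few times. Such a path goes backwards in the topological order only a few times, so one of its backward moves skips many clusters.

Finally, we fix disjoint \emph{rails} through a cluster of width $k^3$ and grow a tree of rails from a root. Many leaves give many rails that can be reached independently. Otherwise, the tree has many long segments without branching. In each of them, either the tree can get past a track, or all linkages preserve an order, and then Theorem~\ref{thm:es} gives $k$ cycles. Doing this forwards and backwards gives a hub with about $k$ tracks. Each hub closes one cycle, so $M=O(k)$ suffices. Altogether we need $n/k\ge k\cdot k^3$.

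\section{Constructing strands}\label{sec:strands}

A digraph is \emph{$(\varepsilon,s)$-expanding} if every set $S$ of at most $s$ vertices is left by at least $\varepsilon|S|$ arcs. We use the following standard form of expander pruning.

\begin{lemma}\label{lem:prune}
Let $H$ be $(\varepsilon,s)$-expanding and let $E'$ be a set of arcs. There is a set $U$ of at most $2|E'|/\varepsilon$ vertices such that $H-E'-U$ is $(\varepsilon/2,s-|U|)$-expanding.
\end{lemma}
\begin{proof}
Let $U$ be a largest set of at most $s$ vertices that is left by at most $\varepsilon|U|/2$ arcs of $H-E'$. Then $\varepsilon|U|/2\le|E'|$. If $S$ is non-empty, disjoint from $U$ and of size at most $s-|U|$, then more than $\varepsilon|S\cup U|/2$ arcs of $H-E'$ leave $S\cup U$. More than $\varepsilon|S|/2$ of them start in $S$.
\end{proof}

Throughout Sections~\ref{sec:strands} to~\ref{sec:closing}, $n$ is a sufficiently large even integer, $D$ is a digraph with a well-linked set $Y$ of size $n$ and a feedback vertex set $T$ of size at most $3n$, and $\nu(D)<k\le\sqrt n$. We put $G=D-T$ and $\rho=\lceil\log^{c_1}n\rceil$ for a sufficiently large constant $c_1$.

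\begin{lemma}\label{lem:strands}
There is a family of at most $n^2$ paths in $G$, called \emph{strands}, with the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item Every vertex lies on at most $\Delta:=\lceil\log^3n\rceil$ strands.
\item The intersection graph of the strands has average degree $d\ge n/(k\rho)$.
\item For every $X\subseteq V(D)$ with $|X|\le n/\rho$, there is a subfamily consisting of all but at most $\rho|X|$ strands such that any vertex on the subfamily reaches any other by a path of $D-X$ with at most $\rho$ vertices in $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each partition $(A,B)$ of $Y$ into halves, fix an $A$-$B$-linkage and a $B$-$A$-linkage of order $n/2$. Apply Theorem~\ref{thm:krv} to the matchings given by the former. Let $H$ be the multidigraph on $Y$ with one arc for each path in the $2r$ linkages of the resulting partitions. All in- and out-degrees of $H$ equal $r$, and each vertex of $D$ lies on at most $2r$ of the paths. Every set is entered and left by equally many arcs, so $H$ and its reverse are $(1/12,3n/4)$-expanding.

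Let $E_0$ be the set of arcs whose paths have more than $\lambda=10^9r^2$ vertices in $T$. Then $|E_0|\le 6rn/\lambda\le n/(10^8r)$. Apply Lemma~\ref{lem:prune} with $E_0$ to $H$ and to its reverse, and let $U_0$ be the union of the two deleted sets. The set $E_1$ of arcs incident with $U_0$ has size at most $n/10^6$. We claim the following.
\begin{quote}
$(*)$ If $|E'|\le n/10^4$, then all but at most $96|E'|$ vertices of $Y\setminus U_0$ are pairwise joined, in both directions, by walks of length $O(r\log n)$ in $H-E_0-E'$.
\end{quote}
Indeed, prune both pruned digraphs again, using $E'$. Each loses at most $48|E'|$ vertices and remains $(1/48,0.6n)$-expanding. As degrees are at most $r$, each surviving vertex reaches, and is reached from, more than $0.6n$ vertices within $O(r\log n)$ steps. This proves $(*)$.

Apply $(*)$ repeatedly, with $E'$ consisting of $E_1$ and the arcs of the cycles found so far. We obtain $N'=\Omega(n/(r\log n))$ arc-disjoint cycles of length $O(r\log n)$ in $H-E_0-E_1$. They correspond to closed walks in $D$. The strands are the maximal subpaths in $G$ of the paths represented by the arcs of these cycles. So (S1) holds.

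No $k$ of the closed walks are disjoint. By Tur\'an's Theorem, at least $N'(N'/k-1)/2$ pairs of them intersect. Each walk has only $\log^{O(1)}n$ strands and vertices in $T$. Thus at most $N'\log^{O(1)}n$ pairs meet in $T$, and each other intersecting pair gives its own pair of intersecting strands. This proves (S2).

For (S3), apply $(*)$ to the set $E'$ of the at most $2r|X|$ arcs whose paths meet $X$. Discard the strands whose arc lies in $E'$ or is incident with an exceptional vertex of $(*)$.
\end{proof}

\section{Constructing a robust path of sets}\label{sec:path}

To \emph{cut} $G$ at a vertex $v$ means to subdivide every arc $xy$ with $x\preceq v\prec y$ and to insert the new vertices directly after $v$ in the order. The new vertices form a \emph{section}. A path meets a section at most once.

\begin{definition}
A \emph{$\Lambda$-robust path of sets} of width $w$ and length $M$ consists of sets $Z_0,\dots,Z_M$ of $w$ \emph{ports} each, contained in sections that occur in this order, and a relation ``$x$ \emph{kills} $z$'' between vertices and ports. Let $Z_i(X)$ be the set of ports in $Z_i$ killed by no vertex of $X$. We require the following for all $X$ with $|X|\le w$.
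\begin{enumerate}[label=(R\arabic*)]
\item Every port kills itself, and every vertex kills at most $\Lambda$ ports of each $Z_i$.
\item Every port in $Z_{i-1}(X)$ reaches every port in $Z_i(X)$ in $G-X$.
\item In $G-X$, every port in $Z_i(X)$ reaches vertices on more than $w$ strands, and is reached from vertices on more than $w$ strands.
\end{enumerate}
\end{definition}

We define
\[
\delta=2\sqrt{\log n},\qquad \Gamma=2^{\lceil200\delta\rceil+408},\qquad \Lambda=\Gamma^{21}.
\]
Observe that $\Lambda=2^{O(\sqrt{\log n})}$, while $\Gamma$ exceeds every fixed power of $\log n$.

\begin{theorem}\label{thm:path}
If $M\ge1$, $w\ge M^2$ and $d\ge\Lambda Mw$, then $G$ can be cut so that it contains a $\Lambda$-robust path of sets of width $w$ and length $M$.
\end{theorem}

The proof occupies the rest of this section. We put $\theta=w\Gamma^{19}$, $s=w\Gamma^2$ and $L=\lceil M\log^2n\rceil$.

\subsection{A random walk on the strands}

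For each pair of intersecting strands $x,y$, fix a common vertex $m(xy)$. Order the edges $xy$ of the intersection graph by the position of $m(xy)$, breaking ties arbitrarily. A \emph{switch} is an ordered pair $a=(x,y)$ of intersecting strands. It \emph{departs} from $x$, \emph{lands} on $y$ and has the vertex $m(a)=m(xy)$. Let $\Omega$ be the set of switches. If there are $N$ strands, then $|\Omega|=Nd\le n^4$.

A \emph{successor} of $(x,y)$ is a switch $(y,z)$ such that $yz$ is one of the next $\theta$ edges at $y$ after $xy$. A sequence of switches, each a successor of the previous one, describes a path of $G$, its \emph{route}. The \emph{forward stub} of $a=(x,y)$ is the shortest subpath of $y$ containing the vertices of $a$ and of its successors. The \emph{backward stub} on $x$ is defined symmetrically, using predecessors. A vertex \emph{blocks} $a$ if it lies on one of these stubs.

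Let $P_0(a,b)=1/\theta$ if $b$ is a successor of $a$, and $P_0(a,b)=0$ otherwise. All row and column sums are at most $1$, and at most $N\theta$ rows sum to less than $1$. Add a non-negative matrix $P_1$ such that $P=P_0+P_1$ is doubly stochastic. We consider the Markov chain $P$ started from the uniform distribution, which is stationary. Steps taken according to $P_1$ are \emph{illegal}. Each step is illegal with probability at most $N\theta/|\Omega|=\theta/d$. As the intersection graph is simple, the following holds.
\begin{quote}
$(\dagger)$ Given the past, a step is legal and lands on a prescribed strand with probability at most $1/\theta$. The same holds for the departure strand of a backward step.
\end{quote}

Let $\eta(j)$ be the entropy of the state after $j$ steps, conditional on the initial state. It is non-decreasing in $j$ and at most $\log|\Omega|\le\delta^2$. Hence there is an $\ell=3^i$ with $1\le i\le\lceil\delta\rceil$ and
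\begin{equation}\label{eq:stall}
\eta(3\ell)-\eta(\ell)\le\delta .
\end{equation}
Note that $3\le\ell\le\Gamma$. Put $Q=P^\ell$ and $p=P_0^\ell$. Applying $(\dagger)$ to the penultimate step gives $p(a,b)\le\theta^{-2}$. We call $a$ \emph{compatible} with $b$ if
\[
\sum_{y\in\Omega}\min\bigl(p(a,y),p(y,b)\bigr)\ge\Gamma^{-15}.
\]

\begin{lemma}\label{lem:compatible}
Let $a$ be compatible with $b$, and let $X$ be a set of at most $s$ vertices, none of which blocks $a$ or $b$. Then $G-X$ contains a path from $m(a)$ to $m(b)$. Moreover, $a$ has more than $w$ successors and $b$ has more than $w$ predecessors.
\end{lemma}
\begin{proof}
The set $X$ meets at most $\Delta s$ strands and misses the stubs of $a$. By $(\dagger)$, the legal sequences of $\ell$ steps from $a$ whose routes meet $X$ have total probability at most $\ell\Delta s/\theta\le\Delta\Gamma^{-16}$. The same holds backwards from $b$. If there were no path as claimed, then for each $y$ either all these routes from $a$ to $y$ or all those from $y$ to $b$ would meet $X$. The sum above would then be at most $2\Delta\Gamma^{-16}<\Gamma^{-15}$.

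Finally, the sum is at most the number of successors of $a$ divided by $\theta$, and $\theta\Gamma^{-15}>w$. The argument for $b$ is symmetric.
\end{proof}

\subsection{Cells and boxes}

A \emph{thread} is a run of the chain with $2\ell L$ steps. It is \emph{legal} if all its steps are legal and it visits no strand twice. By $(\dagger)$ and our assumptions on $d$ and $w$, a random thread fails to be legal with probability at most
\[
2\ell L\theta/d+(2\ell L+2)^2/\theta\le0.15 .
\]
Divide a thread into $L$ parts of $2\ell$ steps. A \emph{block} is a thread together with one of these parts. Its first, middle and last switches $(a,y,b)$ are its \emph{entry}, \emph{centre} and \emph{exit}.

A random block consists of a random thread and a uniformly chosen part. The \emph{mass} of a set of blocks is $|\Omega|$ times its probability. The blocks with a given entry have mass $1$, and so do those with a given exit.

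A \emph{cell} is a set $\mathcal C$ of blocks of legal threads such that
\begin{itemize}
\item $\mathcal C$ has mass at least $\theta^2/\Gamma^7$,
\item some switch, the \emph{pivot}, comes strictly after all entries and strictly before all exits in the order of edges, and
\item for two independent random blocks conditioned to lie in $\mathcal C$, the entry of the first is incompatible with the exit of the second with probability at most $\Gamma^{-2}$.
\end{itemize}
We find cells by dependent random choice (see \cite{FS}).

\begin{lemma}\label{lem:cell}
Every set $\mathcal F$ of blocks of legal threads that has probability at least $1/2$ contains a cell.
\end{lemma}
\begin{proof}
Take a random block with switches $(Y_1,Y_2,Y_3)=(a,y,b)$. Choose $Y_0=o$ with probability $Q(o,a)$, otherwise independently of the block. Then $Y_0,\dots,Y_3$ is a stationary chain with matrix $Q$. For $i<j$, put $h_{ij}=-\log Q^{j-i}(Y_i,Y_j)$.

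Let $\xi=h_{03}-h_{ij}$. By \eqref{eq:stall} we have $\mathbb E\xi\le\delta$. Since $Q$ is doubly stochastic,
\[
\mathbb E\,2^{-\xi}\le\sum_{x_0,x_3}\frac{Q^3(x_0,x_3)}{|\Omega|}\sum_{x_i}Q^i(x_0,x_i)\sum_{x_j}Q^{3-j}(x_j,x_3)=1 .
\]
So the negative part of $\xi$ has expectation at most $1$, and $\mathbb E|\xi|\le\delta+2$. With $t=100(\delta+2)$, each of the following eight events has probability at most $1/100$:
\begin{itemize}
\item $|h_{03}-h_{ij}|>t$, for one of the five pairs $(i,j)\ne(0,3)$;
\item $h_{03}>\log|\Omega|+7$;
\item the thread is legal and $p(a,y)<Q(a,y)/100$, and likewise for $(y,b)$.
\end{itemize}
If the thread is legal and none of them occurs, let $c=2^{\lceil h_{03}\rceil+\lceil t\rceil+7}$ or its half, whichever lies in $[2^{h_{03}+t+7},2^{h_{03}+t+8})$. As $\Gamma\ge2^{2t+8}$, we then have
\begin{equation}\label{eq:typical}
1/c\le Q^{j-i}(Y_i,Y_j)\le\Gamma/c\ \text{ for all }i<j,\qquad p(a,y),\,p(y,b)\ge1/c .
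\end{equation}
There are $O(\log n)$ possible values of $c$, and with probability at least $0.4$ the block lies in $\mathcal F$ and satisfies \eqref{eq:typical}. So we can fix $c$ and $o$ such that the set $\mathcal F'$ of blocks in $\mathcal F$ satisfying \eqref{eq:typical} has
\[
\sum_{\beta\in\mathcal F'}\mass(\beta)\,Q(o,\text{entry of }\beta)\ge1/\Gamma .
\]
Hence $\mass(\mathcal F')\ge c/\Gamma^2$. Also, $c\ge\theta^2$ because $p\le\theta^{-2}$.

For $j=1,2,3$, let $U_j=\{x: Q^j(o,x)\ge1/c\}$, so that $|U_j|\le c$. Say that $y\in U_2$ \emph{joins} $(a,b)\in U_1\times U_3$ if $p(a,y),p(y,b)\ge1/c$. Call $(a,b)$ \emph{poor} if it is joined by fewer than $c\,\Gamma^{-15}$ switches. A pair that is not poor is compatible.

The blocks of $\mathcal F'$ with a given triple $(a,y,b)$ have mass at most $\Gamma^2/c^2$. So the blocks whose entry and exit are joined by fewer than $c/(2\Gamma^4)$ switches have mass at most $c/(2\Gamma^2)$. For $y\in U_2$, let $\mathcal F_y$ consist of the blocks of $\mathcal F'$ whose entry and exit are joined by $y$. Let $u_y$ be the number of poor pairs joined by $y$. Then
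\[
\sum_{y\in U_2}\mass(\mathcal F_y)\ge\frac{c^2}{4\Gamma^6}
\qquad\text{and}\qquad
\sum_{y\in U_2}u_y\le\frac{c^3}{\Gamma^{15}} .
\]
Therefore some $y$ satisfies
\[
\mass(\mathcal F_y)\ge\frac{c}{8\Gamma^6}+\frac{\Gamma^9u_y}{8c}.
\]
This mass is at least $\theta^2/\Gamma^7$. The switch $y$ joins the entry of any block of $\mathcal F_y$ and the exit of any other. So it is a pivot, and the probability of incompatibility is at most
\[
\frac{u_y}{\mass(\mathcal F_y)^2}\le\frac{8c}{\Gamma^9\mass(\mathcal F_y)}\le64\Gamma^{-3}\le\Gamma^{-2}. \qedhere
\]
\end{proof}

A \emph{box} is a set of $s$ blocks from one cell such that, for all but at most $s^2/\Gamma$ ordered pairs of its blocks, the entry of the first is compatible with the exit of the second. Put $\Lambda_0=\lceil\log^6n\rceil$ and $N_1=\lceil|\Omega|/(2\ell L\theta)\rceil$. Note that $N_1\le2|\Omega|/(2\ell L\theta)$.

\begin{lemma}\label{lem:boxes}
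There is a family of at most $N_1$ legal threads such that every vertex blocks at most $\Lambda_0$ switches on these threads, counted with multiplicity, and at least $N_1L/5$ of their blocks can be partitioned into boxes.
\end{lemma}
\begin{proof}
Repeated use of Lemma~\ref{lem:cell} gives disjoint cells of total probability at least $0.35$. Sample $N_1$ threads independently and keep the legal ones.

For a strand $x$ and a vertex $v$ on $x$, at most $4\theta$ switches have a stub on $x$ through $v$. The expected number of sampled threads containing such a switch is at most $N_1(2\ell L+1)\cdot4\theta/|\Omega|\le12$. There are only $n^{O(1)}$ different sets of switches of this form. By Chernoff's bound, with probability at least $0.99$ each of them is met by at most $\log^2n$ threads. A legal thread has at most two switches with a stub on $x$. Together with (S1), this gives the first assertion.

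Because of the pivot, a thread has at most one block in any cell. Given which threads contribute to a cell, their blocks are therefore independent random blocks of this cell. Split them, in the order of the threads, into groups of size $s$, dropping the remainder. The expected number of sampled blocks in a cell is at least $\theta/(2\ell\Gamma^7)\ge100s$, so the remainders contain at most $N_1L/100$ blocks in total. A group has at most $s^2/\Gamma^2+s\le2s^2/\Gamma^2$ incompatible pairs in expectation, so it fails to be a box with probability at most $2/\Gamma$.

The expected number of blocks in boxes is thus at least $0.3N_1L$, and this number never exceeds $N_1L$. It is at least $N_1L/5$ with probability at least $1/8$.
\end{proof}

\subsection{Linking the boxes}

Fix threads and boxes as in Lemma~\ref{lem:boxes}, and put $w_1=\lfloor s/(8\Lambda_0)\rfloor\ge w\Gamma$. A \emph{link} from a box $B$ to a box $B'$ is a linkage of order $w_1$ in $G$ from the vertices of the exits of $B$ to the vertices of the entries of $B'$. A link lies between the vertices of the two pivots. As $w_1\ge2$, the vertex of the first pivot is strictly earlier than that of the second.

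The next lemma counts paths in an acyclic digraph of small local connectivity. It is in the spirit of Mader's theorem \cite{Mad} that large out-degree forces two vertices of large local connectivity.

\begin{lemma}\label{lem:chain}
There is a sequence of $8M$ boxes in which each box has a link to the next.
\end{lemma}
\begin{proof}
Suppose not. Classify the boxes by the length of a longest such sequence ending in them. There are fewer than $8M$ classes, and there is no link within a class.

Call a block in a box \emph{final} if no later block of its thread lies in a box of the same class. Each class has at most $N_1$ final blocks. So in some class at most a fraction $40M/L\le40/\log^2n$ of the blocks are final. Let this class have $\beta\le n^4$ boxes.

Form a multidigraph on these boxes. Whenever two blocks of a thread are consecutive among its blocks in this class, add an arc from the box of the first to the box of the second. This digraph is acyclic. A path in it is \emph{good} if, at every inner box, the entry of the block at which it arrives is compatible with the exit of the block from which it leaves.

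Let $t=\lceil10\log n\rceil$. Start at a uniformly random box, and $t$ times leave the current box from a uniformly random block. At each step, any given block is the block of arrival with probability at most $1/(\beta s)$. So the process meets a final block or an incompatible pair with probability at most $t(40/\log^2n+1/\Gamma)\le1/2$. Hence there are at least $\beta s^t/2$ good paths with $t$ arcs.

Let $\pi_j$ be the largest number of good paths with $j$ arcs between two given boxes, so that $\pi_0=1$. For distinct boxes $B,B'$ of the class, Menger's Theorem gives a set $X$ of fewer than $w_1$ vertices separating the exits of $B$ from the entries of $B'$. Each arc represents a piece of a thread, running from an exit to an entry. Mark the arc if $X$ blocks a switch of this piece, ends included. At most $\Lambda_0w_1$ arcs are marked.

By Lemma~\ref{lem:compatible}, a good $B$-$B'$-path without marked arcs would give a path of $G-X$ from an exit of $B$ to an entry of $B'$. So every good $B$-$B'$-path has a marked arc, and
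\[
\pi_j\le\Lambda_0w_1\sum_{i=1}^{j}\pi_{i-1}\pi_{j-i}.
\]
Comparison with the Catalan numbers gives $\pi_t\le(4\Lambda_0w_1)^t\le(s/2)^t$. Thus $\beta s^t/2\le\beta^2(s/2)^t$, that is, $2^t\le2\beta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
By Lemma~\ref{lem:chain}, there are boxes $B_0,\dots,B_{3M+4}$ and links $\mathcal L_i$ from $B_{i-1}$ to $B_i$. Associate with each path of $\mathcal L_i$ a block of $B_{i-1}$ at whose exit it starts and a block of $B_i$ at whose entry it ends. We call this exit and this entry the \emph{switches of the path}.

Say that $R\in\mathcal L_i$ and $R'\in\mathcal L_{i+1}$ \emph{fit} if the entry switch of $R$ is compatible with the exit switch of $R'$. At most a fraction $s^2/(\Gamma w_1^2)\le1/100$ of these pairs do not fit. A path is \emph{regular} if it fits at least two thirds of the paths in each neighbouring link. At most $0.06w_1$ paths of a link are irregular.

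A set $X$ \emph{spares} a path if it misses the path and blocks neither of its switches. If $|X|\le w$, then $X$ spares all but $(1+2\Lambda_0)w\le w_1/10$ paths of each link. Lemma~\ref{lem:compatible} now has two consequences for such sets $X$.
\begin{enumerate}[label=(\roman*)]
\item In $G-X$, the end of some regular path of $\mathcal L_i$ reaches the start of some regular path of $\mathcal L_{i+1}$.
\item If $R\in\mathcal L_{i-1}$ and $R'\in\mathcal L_{i+1}$ are regular and spared, then some spared path of $\mathcal L_i$ fits both. So the end of $R$ reaches the start of $R'$ in $G-X$.
\end{enumerate}
Let $0\le j\le M$ and $i=3j+2$, and let $v_j$ be the vertex of the pivot of $B_i$. By (i) and Menger's Theorem, there are $w+1$ disjoint paths from ends of regular paths of $\mathcal L_i$ to starts of regular paths of $\mathcal L_{i+1}$. Keep $w$ of them that avoid $v_j$. Cut $G$ at $v_j$, and let $Z_j$ consist of the $w$ new vertices on these paths.

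An original vertex $x$ kills a port if it lies on the path of this port, or if $\{x\}$ does not spare one of the two link paths which that path connects. A new vertex kills the same ports as the tail of the original arc on which it lies. Then (R1) holds, as $1+2(1+2\Lambda_0)\le\Lambda$.

To check (R2) and (R3), replace the new vertices of $X$ by these tails. Property (R2) follows from (ii). For (R3), a port in $Z_j(X)$ reaches the end of a spared regular path. By Lemma~\ref{lem:compatible}, the entry switch of this path has more than $w$ successors. They land on distinct strands, and their vertices lie on a stub that avoids $X$. The backward statement is symmetric.
\end{proof}

\section{Closing the path into a cycle}\label{sec:closing}

As in \cite{HKMM2,CILNS}, we look for a stretch of the path that is avoided by a return linkage. Property (S3) makes it sufficient to consider $\rho+2$ stretches.

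\begin{theorem}\label{thm:cycle}
Let $M\ge1$, and let $w\ge\Lambda M^2$ be a multiple of $2\Lambda^2$ with $n\ge\Lambda^2kMw$. Then a subdivision of $D$ contains a cycle of $\Lambda^4$-linked sets of width $w/2$ and length $M$.
\end{theorem}
\begin{proof}
Let $J=\rho+2$. By (S2) and Theorem~\ref{thm:path}, after subdividing we have a $\Lambda$-robust path of sets of width $w$ and length $J(M+2)$. Put $W_j=Z_{j(M+2)}$.

For $1\le j\le J$, \emph{stage $j$} consists of the vertices of $G$ after the section of $W_{j-1}$, up to and including the section of $W_j$. Let $C_j(X)$ be the set of vertices of stage $j$ that reach $W_j(X)$ in $G-X$, and let $C_0(X)=W_0(X)$. These sets shrink as $X$ grows.

\medskip\noindent\textbf{Claim.} \emph{There are $j\ge1$ and a set $X$ with $|X|\le w/(2\Lambda)$ such that $D-(C_j(X)\setminus W_j)$ contains a $W_j(X)$-$W_{j-1}(X)$-linkage of order $w/\Lambda^2$.}
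\medskip

Suppose not. Put $X^0=\emptyset$. Given $X^r$, choose for every $j\ge1$ a set of fewer than $w/\Lambda^2$ vertices separating $W_j(X^r)$ from $W_{j-1}(X^r)$ in $D-(C_j(X^r)\setminus W_j)$. Add these $J$ sets to $X^r$ to obtain $X^{r+1}$. Let $X^*=X^{R+1}$, where $R=(\rho+1)(J+1)$. Then $|X^*|\le(R+1)Jw/\Lambda^2\le w/(2\Lambda)$, so every step is justified.

We have $\rho|X^*|<w$. By (R3) and (S3), there is a path $P$ in $D-X^*$ from $W_J(X^*)$ to $W_0(X^*)$ with at most $\rho$ vertices in $T$. (To apply (S3), replace subdivision vertices of $X^*$ by the tails of their arcs.) The maximal subpaths of $P$ in $G$ are its \emph{rounds}, and there are at most $\rho+1$ of them.

Let $\mu_r(i)$ be the least $j$ such that round $i$ meets $C_j(X^r)$, or $J+1$ if there is none. This is non-decreasing in $r$. Hence $\mu_r=\mu_{r+1}=:\mu$ for some $r\le R$. The value of $\mu$ is $J$ on the first round and $0$ on the last. Since $J=\rho+2$, some $j\in\{1,\dots,J-1\}$ is not a value of $\mu$.

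Let $i$ be the first round with $\mu(i)<j$, and let $u\in C_{\mu(i)}(X^{r+1})$ lie on this round. The previous rounds avoid $C_j(X^r)$. So does round $i$ up to $u$, since $u$ is earlier than stage $j$. Using (R2), go from $W_j(X^*)$ to the start of $P$ in $G-X^*$. Follow $P$ to $u$. From $u$, go to $W_{\mu(i)}(X^{r+1})$ and, by (R2), on to $W_{j-1}(X^{r+1})$ in $G-X^{r+1}$. This walk avoids both $X^{r+1}$ and $C_j(X^r)\setminus W_j$. That contradicts the choice of $X^{r+1}$ and proves the claim.

\medskip
Take $j$, $X$ and a linkage $\mathcal B$ as in the claim. We may assume that its paths meet $W_j(X)\cup W_{j-1}(X)$ only in their ends. Each of the $M+1$ sets $Z_i$ strictly between $W_{j-1}$ and $W_j$ has at least $w/2$ ports not killed by $X$. Choose $w/2$ of them, and call the resulting sets $Z'_0,\dots,Z'_M$.

For $i\ge1$, let $S_i$ be the union of all $Z'_{i-1}$-$Z'_i$-paths in $G-X$. Let $S_0$ be the union of $\mathcal B$, all $Z'_M$-$W_j(X)$-paths in $G-X$, and all $W_{j-1}(X)$-$Z'_0$-paths in $G-X$. Apart from $\mathcal B$, all these paths lie in $C_j(X)\cup W_{j-1}(X)$. So (C2), (C3) and the condition on sources and sinks hold.

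Finally, let $A\subseteq Z'_{i-1}$ and $B\subseteq Z'_i$ have size greater than $\Lambda^4|X'|$. Then $|X'|<w/\Lambda^4$, and each of $A$ and $B$ contains a port not killed by $X'$. For $i\ge1$, (R2) applied to $X\cup X'$ gives an $A$-$B$-path in $S_i-X'$. For $i=0$, at most $(2\Lambda+1)|X'|<|\mathcal B|$ paths of $\mathcal B$ meet $X'$ or have an end killed by $X'$. Take any other path of $\mathcal B$ and apply (R2) at both ends.
\end{proof}

\section{Hubs}\label{sec:hubs}

In this section we prove the following.

\begin{theorem}\label{thm:cycles}
There is a constant $c_2$ such that every cycle of $\alpha$-linked sets of length $7k$ and width $w\ge2$ with $w\ge c_2\alpha^8k^3\log^2w$ contains $k$ disjoint cycles.
\end{theorem}

Fix such a cycle of linked sets, and suppose that it has no $k$ disjoint cycles. We put $g=40\alpha k^2$.

\subsection{Reaching many tracks from one root}

\begin{lemma}\label{lem:onesided}
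Let $S_{i+1}$ and $S_{i+2}$ be among the clusters $S_1,\dots,S_{7k}$, and let $\mathcal R$ be a $Z_i$-$Z_{i+2}$-linkage in $S_{i+1}\cup S_{i+2}$. Let $r_0\in\mathcal R$. Suppose that we are given $q=200\alpha K$ disjoint \emph{groups} of $g$ paths each in $\mathcal R\setminus\{r_0\}$. Then $S_{i+1}\cup S_{i+2}$ contains $K$ disjoint paths, called \emph{tracks}, such that
\begin{enumerate}[label=(T\arabic*)]
\item the tracks start at the starts of paths from distinct groups and end in $Z_{i+2}$, and
\item for each track, some path from the start of $r_0$ to the end of this track avoids all other tracks.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the $qg$ paths in the groups \emph{rails}. The start of $r_0$ reaches every vertex of $Z_{i+1}$. For each rail, consider its earliest vertex reachable from the start of $r_0$. The $qg/2$ rails for which this vertex is earliest form the \emph{base}. The vertex in $Z_{i+1}$ of each base rail can be reached from the start of $r_0$ inside $S_{i+1}$ without meeting a rail outside the base. Our tracks will follow rails outside the base through $S_{i+1}$. So for (T2) it suffices to find paths in $S_{i+2}$ from these vertices of the base rails.

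In $S_{i+2}$, choose at least $qg/(2\alpha)$ disjoint paths, the \emph{columns}, from the vertices of the base rails in $Z_{i+1}$ to the ends of the other rails. A column consists of subpaths of rails and of \emph{jumps}. A jump has both ends on rails, but no arc and no inner vertex on a rail.

\medskip\noindent\textbf{Growing a tree.}
We scan the vertices of $S_{i+2}$ in topological order and build a tree. Its root $*$ represents the base, and its other nodes are rails. When a column arrives at a non-base rail $r$ at which no column has arrived before, $r$ is added to the tree. Its parent is the rail on which the jump started, or $*$ if that rail is in the base. We declare $r$ a \emph{gate} if
\begin{itemize}
\item its group does not yet contain a gate, and
\item it has at least $g$ ancestors other than $*$, and none of the nearest $g$ is a gate.
\end{itemize}
The first $2k$ columns arriving at a gate are \emph{stopped}: we delete everything after their first vertex on the gate. Deleted parts are ignored from then on.

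For a gate $r$, let $a(r)$ be the last vertex at which a column is stopped on $r$. For any other rail of the tree, let $a(r)$ be the vertex of first arrival. For a base rail, let $a(r)$ be its vertex in $Z_{i+1}$. Every jump from $r$ starts at or after $a(r)$. Consequently, the path of the tree from $*$ to $r$ gives a path from the base to $a(r)$, and on to the end of $r$, which meets only the base, $r$ and the ancestors of $r$.

At most $2kq\le qg/(4\alpha)$ columns are stopped. The others end on distinct rails, so the tree contains at least $qg/(4\alpha)$ rails.

\medskip\noindent\textbf{Many leaves or many gates.}
Go through the rails of the tree, children before parents. Select a rail if no rail of its group and none of its descendants has been selected. No selected rail is an ancestor of another. So if $K$ rails are selected, they are the required tracks.

Assume that fewer than $K$ are selected, and let $F$ be the subtree formed by $*$, the selected rails and their ancestors. It has fewer than $K$ leaves. Every rail of the tree outside $F$ belongs to the group of a selected rail.

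Let $\gamma$ be the number of gates. At most $g(\gamma+K)$ rails belong to a group containing a gate or a selected rail. Every other rail of the tree lies in $F$ and has a gate or $*$ among its nearest $g$ ancestors. Partition $F-*$ into fewer than $K$ descending paths. Each of these other rails is among the first $g$ rails of such a path, or among the $g$ rails following a gate on it. Hence $qg/(4\alpha)\le2g(\gamma+K)$, which gives $\gamma\ge24K$.

For a gate $v$, let $\sigma(v)$ be the set of its nearest $g$ ancestors. Call $v$ \emph{clean} if it is a non-leaf of $F$ and every rail of $\sigma(v)$ has exactly one child in $F$. Gates lie in distinct groups, so fewer than $K$ gates are outside $F$. Fewer than $K$ gates are leaves of $F$. Any other gate $v$ that is not clean is determined by the edge of $F$ leading towards $v$ from the lowest branching rail of $\sigma(v)$, and fewer than $2K$ edges lead down from branching nodes of $F$. So at least $20K$ gates are clean.

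For a clean gate $v$, let $\hat\sigma(v)$ consist of $\sigma(v)$ and all descendants of its rails, except for $v$ and the descendants of $v$. Then $\hat\sigma(v)\cap F=\sigma(v)$, and the sets $\hat\sigma(v)$ are pairwise disjoint.

\medskip\noindent\textbf{Getting past one track.}
Fix a clean gate $v$ and any set of at least $g/2$ rails of $\sigma(v)$, which we call \emph{live}. As $v$ has a child, $2k$ columns are stopped at $v$. Let $Q_1,\dots,Q_{2k}$ be their final subpaths, each starting at the last vertex before its end that lies on a rail outside $\hat\sigma(v)$. Let $G_v$ be the union of the live rails and of $Q_1,\dots,Q_{2k}$.

In $G_v$, a \emph{lane} is a path from the start of a live rail to the end of a live rail. A \emph{bypass} is a path from the start of some $Q_j$ to the end of some $Q_{j'}$.

\medskip\noindent\textbf{Claim.} \emph{Some lane is disjoint from some bypass.}
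\medskip

Suppose not. Then every $Q_j$ meets every live rail. For a live rail $r$, let $\varphi(r)$ and $\psi(r)$ be its first and last vertex on $Q_1\cup\dots\cup Q_{2k}$. We make two observations.

\emph{First, if $\varphi(r)\prec\varphi(r')$, then every $Q_j$ meets $r'$ after first meeting $r$.} Otherwise, follow the path $Q_{j'}$ containing $\varphi(r)$ up to this vertex, then $r$ up to the first vertex of $Q_j$ on $r$, and then the rest of $Q_j$. This bypass avoids the lane $r'$.

\emph{Second, let $P$ and $P'$ be disjoint lanes, from $r$ to $t$ and from $r'$ to $t'$, respectively. If $\varphi(r)\prec\varphi(r')$, then $\psi(t)\prec\psi(t')$.} Suppose instead that $\psi(t')\prec\psi(t)$. The lane $P$ passes through $\varphi(r)$ and then $\psi(t)$. Follow some $Q_j$ up to $\varphi(r)$, then $P$ up to $\psi(t)$, and then the rest of the path $Q_{j'}$ containing $\psi(t)$. All vertices of $P'$ on $Q_1\cup\dots\cup Q_{2k}$ lie between $\varphi(r')$ and $\psi(t')$ in the order $\prec$. So this bypass avoids $P'$.

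Let $A$ be the set of the $g/4$ live rails with the earliest $\varphi$, and let $B$ be the set of the $g/4$ live rails with the latest $\varphi$. By Observation~\ref{obs:compose}, the clusters other than $S_{i+1}$ and $S_{i+2}$ contain a linkage of order at least $g/(8\alpha)\ge4k^2$ from the ends of $B$ to the starts of $A$. Order its paths by the value of $\psi$ on the rail from whose end they leave. By Theorem~\ref{thm:es}, there are $2k$ of them for which the values of $\varphi$ on the rails they enter are monotone.

Let $A'\subseteq A$ and $B'\subseteq B$ be the rails used by these $2k$ paths. A set of fewer than $2k$ vertices misses a rail of $A'$, a rail of $B'$ and some $Q_j$. By the first observation and Menger's Theorem, $G_v$ contains $2k$ disjoint lanes from $A'$ to $B'$. By the second observation, they join $A'$, ordered by $\varphi$, to $B'$, ordered by $\psi$, in order. Together with the $2k$ returning paths, they realise the identity or the reversal of $2k$ elements. Either permutation has at least $k$ cycles, so we obtain $k$ disjoint cycles. This contradiction proves the claim.

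\medskip\noindent\textbf{Combining the lanes.}
We choose $3K$ clean gates $v$, one at a time, each with a lane $P_v$ and a bypass disjoint from it. In each step, the live rails are the rails of $\sigma(v)$ whose group is not yet used by the start of a chosen lane. The used groups contain at most $3Kg$ rails, so at most $6K$ clean gates have fewer than $g/2$ live rails. Hence a new gate is always available.

The lane $P_v$ lies on rails of $\hat\sigma(v)$ and on jumps between such rails. So the lanes are disjoint, and they satisfy (T1).

Let $u(v)\notin\hat\sigma(v)$ be the rail on which the bypass of $v$ starts. Join two chosen gates $v,v'$ by an edge if $u(v)\in\hat\sigma(v')$. This graph has $3K$ vertices and at most $3K$ edges. By Tur\'an's Theorem it has an independent set $I$ of size $K$. Our tracks are the lanes $P_v$ with $v\in I$. Put $\Sigma=\bigcup_{v\in I}\hat\sigma(v)$.

We show that, for every rail $r\notin\Sigma$ of the base or the tree, $a(r)$ can be reached from the base without meeting a track. We use induction on the position of $a(r)$ in $\prec$. Base rails are trivial. If $r\in I$, then $u(r)\notin\Sigma$. Go from $a(u(r))$ along $u(r)$, the bypass of $r$, and $r$. The bypass avoids $P_r$ by construction. It avoids the other tracks because it uses no rail of $\Sigma\setminus\hat\sigma(r)$ and no jump between two such rails. If $r\notin I$, then the parent of $r$ is not in $\Sigma$, and we use the jump by which $r$ was added to the tree.

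Finally, let $v\in I$. The parent of the top rail of $\sigma(v)$ is not in $\Sigma$. From there, descend the tree within $\sigma(v)$ to the rail on which $P_v$ ends, and follow this rail to its end. This meets no track other than $P_v$, which proves (T2).
\end{proof}

\subsection{Two-sided hubs}

\begin{definition}
A \emph{hub} of order $K$ from $Z_i$ to $Z_j$ is a $Z_i$-$Z_j$-linkage of order $K$ in $S_{i+1}\cup\dots\cup S_j$, whose paths are again called \emph{tracks}, with the following property. For any two tracks $P$ and $P'$, these clusters contain a path from the start of $P$ to the end of $P'$ that avoids all remaining tracks.
\end{definition}

To apply Lemma~\ref{lem:onesided} in both directions to the same tracks, we give each future track a private group of rails. Put $\mu=4\alpha(1+\ln w)$.

\begin{lemma}\label{lem:forest}
Let $A\subseteq Z_{i-1}$ and $B\subseteq Z_i$ with $1\le|A|\le|B|$. Then $S_i$ contains at least $|A|/\mu$ disjoint out-arborescences rooted in $A$, each containing at least $|B|/(2|A|)$ vertices of $B$.
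\end{lemma}
\begin{proof}
Let $c=2\alpha|B|/|A|$. Suppose that there is no flow as in Theorem~\ref{thm:confluent}. By the max-flow min-cut theorem, some set $X$ separates $A$ from more than $c|X|\ge\alpha|X|$ vertices of $B$. Then $|X|<|B|/c$, so $|A|>\alpha|X|$. This contradicts (C1).

So Theorem~\ref{thm:confluent} applies. The arborescences with at least $|B|/(2|A|)$ vertices of $B$ cover at least half of $B$. Hence there are at least $|B|/(2c(1+\ln w))=|A|/\mu$ of them.
\end{proof}

\begin{lemma}\label{lem:hub}
Let $K=9\alpha^2k$ and $3\le i\le7k-3$. There is a hub of order $K$ from $Z_{i-3}$ to $Z_{i+3}$.
\end{lemma}
\begin{proof}
Put $q'=200\alpha K$, $q=200\alpha q'$ and $K_0=\lceil\mu^2(q+1)\rceil$. For a suitable $c_2$ we have $w\ge4\alpha K_0g$. By Observation~\ref{obs:compose}, there are a $Z_{i+1}$-$Z_{i+3}$-linkage $\mathcal R^+$ and a $Z_{i-3}$-$Z_{i-1}$-linkage $\mathcal R^-$ in the respective clusters, each of order at least $w/(2\alpha)\ge2K_0g$.

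Apply Lemma~\ref{lem:forest} in $S_{i+1}$ to $K_0$ vertices of $Z_i$ and the starts of $\mathcal R^+$. Apply it again, in the reverse of $S_i$, to the roots obtained and the ends of $\mathcal R^-$. This gives $q+1$ vertices $z\in Z_i$, each with an out-arborescence in $S_{i+1}$ containing the starts of $g$ paths of $\mathcal R^+$ and an in-arborescence in $S_i$ containing the ends of $g$ paths of $\mathcal R^-$. Arborescences of different vertices are disjoint. Call these two sets of $g$ paths the forward and backward group of $z$.

Single out one of these vertices, $h$, together with a path $r_0^+$ of its forward group and a path $r_0^-$ of its backward group. Apply Lemma~\ref{lem:onesided} to $r_0^+$ and the other $q$ forward groups. This yields forward tracks for $q'$ of the vertices $z$. Then apply it, with all arcs reversed, to $r_0^-$ and the backward groups of these $q'$ vertices. This yields backward tracks for $K$ of them. For each of these $K$ vertices, join its backward and forward track through its two arborescences.

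To go from the start of one resulting track to the end of another, use (T2) backwards to reach the end of $r_0^-$. Pass through the two arborescences of $h$ to the start of $r_0^+$, and use (T2) forwards.
\end{proof}

\subsection{From hubs to disjoint cycles}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
For $1\le j\le k$, Lemma~\ref{lem:hub} gives a hub of order $K=9\alpha^2k$ from $Z_{7j-7}$ to $Z_{7j-1}$. Consider the union of all their tracks and of the clusters $S_{7j}$ with $j<k$, which lie between consecutive hubs.

Let $3\alpha|X|<K$. More than $\alpha|X|$ ends of tracks of the first hub can be reached in this union from its starts, avoiding $X$. If the same holds for the ends of hub $j$, then at least $K-\alpha|X|$ starts of hub $j+1$ can be reached, and hence at least $K-\alpha|X|-|X|>\alpha|X|$ of its ends. By Menger's Theorem, there are at least $K/(3\alpha)$ disjoint \emph{long tracks}, each using one track of every hub.

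By Observation~\ref{obs:compose}, $S_{7k}\cup S_0$ contains at least $K/(6\alpha^2)$ disjoint paths from ends of long tracks to starts of long tracks. In fact, it contains at least $K/(3\alpha^2)=3k$ of them. To see this, let $\alpha|X|<K/(3\alpha)$, so that $2\alpha|X|<w$. The ends reach all but $\alpha|X|$ vertices of $Z_{7k}$ avoiding $X$, and these reach a start.

Each long track is incident with at most two of these returning paths. So we can choose $k$ of them, $R_1,\dots,R_k$, no two of which are incident with a common long track.

Let $R_j$ run from the end of the long track $P'_j$ to the start of the long track $P_j$. If $P_j=P'_j$, then $P_j\cup R_j$ is a cycle. Otherwise, follow $P_j$ up to hub $j$, change inside this hub to $P'_j$ while avoiding all remaining tracks, follow $P'_j$ to its end, and return along $R_j$. Inside hub $j$, the other cycles use only their own tracks. So the $k$ cycles are disjoint.
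\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $D$, $n$ and $k$ be as in Section~\ref{sec:strands}, and suppose that $n\ge14\Lambda^{35}k^5$. Theorem~\ref{thm:cycle}, with $M=7k$ and $w=2\Lambda^{33}k^3$, gives a cycle of $\Lambda^4$-linked sets of width $\Lambda^{33}k^3$ and length $7k$. As $n$ is large, Theorem~\ref{thm:cycles} gives $k$ disjoint cycles, a contradiction. Hence $n<k^5\cdot2^{O(\sqrt{\log n})}$, which implies
\begin{equation}\label{eq:n}
n\le k^5\cdot2^{O(\sqrt{\log k})}.
\end{equation}
This bound also holds if $k>\sqrt n$ or if $n$ is bounded by a constant.

Let $\Phi(x)=x^5\cdot2^{c\sqrt{\log(x+1)}}$ for a sufficiently large constant $c$. We show that $\tau(D)\le\Phi(\nu)$ by induction on $\nu=\nu(D)$, using a separator recursion as in \cite{FJW}. The case $\nu=0$ is trivial, so let $\nu\ge1$.

Let $\mathfrak B$ be the family of strongly connected subgraphs containing more than $\nu/2$ disjoint cycles. Any two members of $\mathfrak B$ intersect. Let $Y$ be a smallest set meeting all of them. The strong components of $D-Y$ have packing numbers $\nu_i\le\nu/2$ with $\sum_i\nu_i\le\nu$. By induction,
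\[
\tau(D)\le|Y|+\sum_i\Phi(\nu_i)\le|Y|+\Phi(\nu)/16 .
\]
If $|Y|\le\tau(D)/2$, we are done. So let $\tau(D)<2|Y|$.

The set $Y$ is well-linked, by the usual argument for covers of brambles (see \cite{Reed}). Indeed, let $A,B\subseteq Y$ and $|X|<|A|=|B|$. By the minimality of $Y$, some member of $\mathfrak B$ avoids $(Y\setminus A)\cup X$ and thus meets $A$. Likewise, some member avoids $X$ and meets $B$. Their union contains an $A$-$B$-path avoiding $X$.

After dropping at most one vertex, $Y$ has even size $n$ and $\tau(D)\le2n+2$. Either $n<2$, or $\tau(D)\le3n$ and \eqref{eq:n} applies with $k=\nu+1$. In both cases $\tau(D)\le\Phi(\nu)$. The theorem follows, since $\Phi(k-1)\le k^5\cdot2^{c\sqrt{\log k}}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The optimal function $f$ lies between $\Omega(k\log k)$ and $k^{5+o(1)}$. We expect the lower bound to be much closer to the truth, but we could not prove this.

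\begin{question}
Does every digraph without $k$ disjoint cycles have a feedback vertex set of size $O(k\log k)$, or at least of size $k^{1+o(1)}$?
\end{question}

The five powers of $k$ in our bound arise as follows. One is lost in Lemma~\ref{lem:strands}, where we pass from $n$ closed walks to degree $n/k$. One is the number of hubs, and one is the number of tracks in each hub. The last two come from the Erd\H{o}s--Szekeres Theorem.

The last two could be avoided with a good answer to a question about permutations alone. In the claim in Lemma~\ref{lem:onesided}, the returning paths define a permutation. We may pass to any of its patterns, that is, to a subsequence relabelled in order, and we only need this pattern to have many cycles. Monotone patterns guarantee about $\sqrt n$ cycles.

\begin{question}
Does every permutation of length $n$ contain a pattern with $n^{1-o(1)}$ cycles?
\end{question}

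Finally, nothing in Theorem~\ref{thm:cycle} is specific to the way we later close the cycles, although its proof uses a small feedback vertex set. It would be interesting to know whether the random walk of Section~\ref{sec:path} and the hubs of Section~\ref{sec:hubs} also give a small exponent in the Directed Grid Theorem.

\end{document}
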